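\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\p{\partial}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cP{\mathcal P}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cZ{\mathcal Z}
\def\cR{\mathcal R}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\sP{\mathsf P}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\ls{\lesssim}

\begin{document}
\title{Finite time blow-up of monotone solutions to the two-dimensional inhomogeneous Prandtl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
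For a fluid of constant density under a constant outer flow, monotone solutions of the unsteady Prandtl equations stay smooth for all time, by work of Xin--Zhang, Xin--Zhang--Zhao and Jia--Lei--Yuan. For variable density, Gao, Peng and Yao proved local well-posedness in the monotone class. We show that their solutions can blow up. For every $c\in(2,3)$ and every sufficiently small density contrast, we construct $C^\infty$ monotone data whose solution satisfies $\|\p_y\rho(t)\|_{L^\infty}\approx(T_*-t)^{-c}$. There is no force, pressure gradient, vacuum or separation. The singularity forms away from the wall, where a smooth density front pinches to zero thickness along a large self-similar solution of a Burgers equation with anti-dissipation of order $1/3$.
\end{abstract}

\tableofcontents

\section{Introduction}

The boundary layer of an incompressible fluid of variable density, under a constant outer flow $(\varrho_\infty,u_\infty)$, is described in $\Omega=\mathbb T\times\R^+$ by the inhomogeneous Prandtl equations
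\begin{equation}\label{Prandtl}
\left\{\begin{aligned}
&\p_t\rho+u\p_x\rho+v\p_y\rho=0,\\
&\rho(\p_tu+u\p_xu+v\p_yu)-\p_y^2u=0,\qquad \p_xu+\p_yv=0,\\
&(u,v)|_{y=0}=0,\qquad \lim_{y\to\infty}(\rho,u)=(\varrho_\infty,u_\infty),\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{aligned}\right.
\end{equation}
We ask whether Oleinik's monotonicity condition $\p_yu>0$ prevents singularities. Two groups of results bear on this question.

\textbf{(I) Results for monotone solutions.}
For constant density, Oleinik constructed local classical solutions by the Crocco transform \cite{OS}. Proofs by the energy method were given in \cite{AWXY,MW}. Xin and Zhang \cite{XZ} obtained global weak solutions under a favorable pressure gradient, and Xin, Zhang and Zhao \cite{XZZ} proved their uniqueness and interior regularity. Jia, Lei and Yuan \cite{JLY} proved regularity up to the wall and global classical solvability for a constant outer flow. These global results concern an interval in $x$ with inflow data, but the regularity principle behind them is local: a solution is smooth as long as $\p_yu$ is bounded above and below \cite[Theorem 1.1]{JLY}. For variable density, Gao, Peng and Yao \cite{GPY} proved that \eqref{Prandtl} is locally well posed for monotone data in weighted Sobolev spaces.

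\textbf{(II) Results on singularities and instabilities.}
The singularities found in \cite{EE,KVW,CGIM} for the unsteady homogeneous equations occur outside the monotone class, as does the ill-posedness in \cite{GD}. Those of the steady equations in \cite{DM,SWZ} occur where the wall shear vanishes. It is known in fluid mechanics that an interface between two viscous fluids in a shear flow can be unstable; see Hooper and Boyd \cite{HB} and, for boundary layers, Timoshin \cite{Ti}. Blow-up of a smooth transported density has recently been obtained for the porous media equation, with a source in \cite{CM} and without one in \cite{Dai,Zh}. We know of no singularity result for monotone solutions of \eqref{Prandtl}.

\textit{We prove that the global regularity theory of monotone boundary layers fails for variable density, however small the variation is.}

\textbf{Definitions.}
Put $\langle y\rangle=1+|y|$. We write $X\ls Y$ for $X\le CY$, and $X\approx Y$ if $X\ls Y\ls X$. A \emph{regular monotone solution} on $[0,T]$ is a classical solution with $\rho,u,\p_yu\in C^1$ and $\p_y^3u$ continuous, such that
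\[
\rho\approx1,\qquad \p_yu\approx\langle y\rangle^{-3},\qquad |\p_y^2u|\ls\langle y\rangle^{-3},\qquad|\p_y\rho|\ls1 .
\]
The solutions of \cite[Theorem 1.1]{GPY} with weight indices $(\gamma,\sigma_1)=(2,3)$ are of this kind.

\begin{theo}[Blow-up without separation]\label{main}
Let $\varrho_\infty,u_\infty>0$ and $2<c<3$. There is $A_0>0$ such that for every $A\in(0,A_0]$ there are a time $T_*\in(0,\infty)$ and a solution $(\rho,u,v)\in C^\infty([0,T_*)\times\overline\Omega)$ of \eqref{Prandtl} with the following properties.
\begin{enumerate}
\item[(i)] The data satisfy the hypotheses of \cite[Theorem 1.1]{GPY} with $(\gamma,\sigma_1)=(2,3)$, and $\rho_0=\varrho_\infty$ for large $y$.
\item[(ii)] Uniformly on $[0,T_*)\times\Omega$,
\[
(1-A)\varrho_\infty\le\rho\le\varrho_\infty,\qquad \p_yu\approx\langle y\rangle^{-3},\qquad|\p_y^2u|\ls\langle y\rangle^{-3}.
\]
\item[(iii)] The density gradient blows up at the rate
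\[
\|\p_y\rho(t)\|_{L^\infty}\approx(T_*-t)^{-c}.
\]
The density passes from $(1-A)\varrho_\infty$ to $\varrho_\infty$ on a vertical segment of length $O((T_*-t)^c)$, at distance $\approx1$ from the wall.
\item[(iv)] On each $[0,T]$ with $T<T_*$, this is the only regular monotone solution with these data. In particular, none exists on $[0,T_*]$.
\end{enumerate}
\end{theo}

\begin{rema}
By (ii), no continuation criterion for \eqref{Prandtl} can be based only on upper and lower bounds for $\rho$ and $\p_yu$ and a bound for $\p_y^2u$. By (iii), the density loses every modulus of continuity.
\end{rema}

\begin{rema}
The initial density is found by solving backward from the singular time. We do not claim that the blow-up is stable, or that it occurs for generic data.
\end{rema}

Section \ref{s2} explains the mechanism. Section \ref{s3} constructs the self-similar front, and Section \ref{s4} estimates the vorticity that a pinching front generates. Section \ref{s5} corrects an approximate solution. Theorem \ref{main} is proved in Section \ref{s6}. The appendix contains the quoted linear estimates and two elementary lemmas.

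\section{Difficulties and outline of our approach}\label{s2}

\subsection{Reformulation}
The equations are invariant under $(\rho,u)\mapsto(\lambda_1\rho,\lambda_2u)(\lambda_2t,x,\sqrt{\lambda_1\lambda_2}\,y)$, so we take $\varrho_\infty=1$ and $u_\infty=5$. Fix a smooth function $U$ with $U'>0$, $U(Y)=Y$ on $[0,4]$, and $U=5-Y^{-2}$ for large $Y$. Put $\kappa=U''/U'$. We use a variant of the Crocco transform:
\[
u=U(Y),\qquad m=\frac{U'(Y)}{\p_yu},\qquad F=\frac{\p_y^2u}{\rho\,\p_yu},\qquad \cT=\p_t+U(Y)\p_x .
\]
In the variables $(t,x,Y)$ the material derivative is $\cT+(F/m)\p_Y$ and the area element is $m\,dx\,dY$. Hence \eqref{Prandtl} becomes
\begin{equation}\label{Crocco}
\cT m+F_Y=0,\qquad m_Y-\kappa m+\rho m^2F=0,\qquad \cT\rho+\frac Fm\rho_Y=0,\qquad F|_{Y=0}=0 .
\end{equation}
Conversely, a solution of \eqref{Crocco} with $m\approx1$ gives a solution of the Prandtl equations through
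\begin{equation}\label{back}
y=\int_0^Ym\,dY',\qquad u=U(Y),\qquad v=\int_0^Y\big(U(Y)-U(Y')\big)m_x\,dY'.
\end{equation}
For $Y\le4$ the vorticity is $w=1/m$, we have $F=w_Y/\rho$, and $b=wF$ is the acceleration of a particle.

Set $\rho_+=1$ and $\rho_-=1-A$. Fix a smooth nondecreasing function $R$ with $R(r)=\rho_\pm$ for $\pm r\ge1$. The singular time will be $t=0$, and we write $s=-t$.

\subsection{Outline}
This subsection is motivation only. Follow one particle, and let $\eta$ be the velocity relative to it. Suppose that the level curves $\rho=R(r)$ are graphs $\eta=h(t,x,r)$, so that $h_t+hh_x=b$ up to a function of time. They form a front with position $H=h|_{r=0}$ and thickness $\theta=h_r$. If the front is thin, the vorticity solves an Airy problem on each side of it. For $P=H_x$ this gives, to leading order,
\begin{equation}\label{model}
P_t+(HP)_x=\cL P,\qquad \theta_t+(H\theta)_x=0,
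\end{equation}
where $\cL$ is a positive operator of order $1/3$ when $F>0$. Backward in time, the first equation is a supercritical fractal Burgers equation, of the type studied in \cite{KNS}. It has the scaling $x\sim s^3$, $H\sim s^2$. A self-similar solution with $P(t,0)=c/s$ gives $\theta\sim s^c$. If $c>2$, the front becomes thinner even on its own scale, so the approximation improves as $s\to0$.

There are three difficulties. First, we need a large profile, $c>2$, although large solutions of the supercritical equation can form shocks. A Liouville argument shows that the value $c$ at the stagnation point controls the whole profile.

Second, the front is unstable at rate $|k|^{1/3}$ at frequency $k$. So its position must be solved backward in time, while its thickness must be solved forward to remain smooth. The coupling loses derivatives but gains powers of the distance to the singular point. We mollify it, which leaves an error vanishing to infinite order at that point.

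Third, this error must be removed. For reversible equations one does so by solving from the singular time, as in \cite{Me,KST}. Here the vorticity equation is parabolic. We solve forward for the vorticity and backward for the density. The coupling terms then cancel in the energy estimate, much as in the monotonicity argument for mean field games \cite{LL}. An artificial damping keeps the vorticity correction flat at the singular point. We put the same term as a force into the equation for the approximate vorticity, and at a fixed point the two cancel exactly.

\subsection{Notation}
Let $\chi$ be smooth, even and nonincreasing on $\R^+$, with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. Put
\[
\ve=\tfrac1{20}\min(c-2,3-c),\qquad p=9/\ve,\qquad \ell=(s^6+x^2+\eta^6)^{1/6}.
\]
For functions on the line $x\in\R$ we set $d=\ell$. On $\mathbb T=[-\pi,\pi]$ we cap this distance at a small scale $\delta$. That is, $d/\delta$ is a fixed smooth nondecreasing function of $\ell/\delta$, with $d=\ell$ for $\ell\le\delta$ and $d=2\delta$ for $\ell\ge3\delta$. In both cases $d_0=d|_{\eta=0}$.

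A function $g(t,x,r)$ belongs to $S^a$ if all the seminorms
\[
\|g\|_{a,n}=\sum_{j+l\le n}\|d_0^{\,3j-a}\p_x^j\p_r^lg\|_{L^\infty}
\]
are finite. No regularity in time is required. We call $g$ \emph{flat} if it lies in every $S^a$. In Sections \ref{s3} and \ref{s4}, every conclusion $g\in S^a$ has \emph{fixed loss}: its seminorm of order $n$ is bounded in terms of the seminorms of the data of order at most $n+k$, where $k$ is an absolute integer.

The parameters are chosen in the order $A,\gamma,\delta,s_1,d_1,s_0$. Constants may depend on the parameters already fixed.

\section{The self-similar front}\label{s3}

In this section $x\in\R$. With principal cube roots and $a_0=-\mathrm{Ai}'(0)/\mathrm{Ai}(0)>0$, let $\cL$ have the symbol
\begin{equation}\label{symbol}
\widehat\cL(k)=\frac{a_0A}{\rho_+^{2/3}(ik)^{-1/3}+\rho_-^{2/3}(-ik)^{-1/3}}
=a_0A\,\frac{\rho_+^{2/3}(ik)^{1/3}+\rho_-^{2/3}(-ik)^{1/3}}{\rho_+^{4/3}+(\rho_+\rho_-)^{2/3}+\rho_-^{4/3}} .
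\end{equation}
The second expression shows that, for two constants $k_\pm>0$,
\[
\cL g(x)=\int_\R\big(g(x)-g(x+x')\big)\,k_{\operatorname{sgn}x'}\,|x'|^{-4/3}dx'.
\]
By Lemma \ref{mult}, $\cL$ maps $S^a$ to $S^{a-1}$ for $-3<a<0$.

\begin{prop}\label{profile}
There is a smooth function $\sP\ge0$ on $\R$ such that, with $V(\xi)=3\xi+\int_0^\xi\sP$,
\begin{equation}\label{prof}
(V\sP)'=2\sP+\cL\sP,\qquad \sP(0)=c,\qquad|\sP^{(j)}(\xi)|\ls\langle\xi\rangle^{-1/3-j}\quad(j\ge0).
\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{profile}}
We use a nonlinear lower bound in the spirit of Constantin and Vicol \cite{CV}. If $g$ is smooth and bounded and $g'(\xi)=\|g'\|_\infty$, then
\begin{equation}\label{CV}
\cL g'(\xi)\gtrsim\|g'\|_\infty^{4/3}\|g\|_\infty^{-1/3}.
\end{equation}
To prove it, discard the nonnegative contribution of $|x'|<L$, integrate by parts in the rest, and optimize in $L$.

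\textbf{Step 1: a one-sided inequality.}
Let $0\le\sP\le M$ be smooth, let $V(0)=0$ and $V'\ge3$, and suppose that $g:=2\sP+\cL\sP-(V\sP)'\ge0$. Put $\mathsf H(\xi)=\int_0^\xi\sP$. Integrate over $(0,\xi)$, and drop the nonpositive contribution to $\int_0^\xi\cL\sP$ of the values of $\sP$ outside this interval. This gives
\begin{equation}\label{Volterra}
V\sP(\xi)+\int_0^\xi g\le2\mathsf H(\xi)+C\int_0^\xi\sP(\xi')\big(\xi'^{-1/3}+(\xi-\xi')^{-1/3}\big)d\xi'\qquad(\xi>0).
\end{equation}
There is a symmetric inequality for $\xi<0$. The last integral is $O(M\xi^{2/3})$, so $3\xi\mathsf H'\le2\mathsf H+CM\xi^{2/3}$. Hence $\sP\ls M\xi^{-1/3}\log\xi$ for large $\xi$. The integral is then $O(M\xi^{1/2})$, and repeating the argument gives
\begin{equation}\label{decay}
\sP\ls M\langle\xi\rangle^{-1/3}.
\end{equation}

\textbf{Step 2: solutions with a distant source.}
Fix a nonzero $0\le g\in C_c^\infty(1,2)$, and let $g_L=g(\cdot/L)$ for $L\ge1$. For $M>c$, consider the smooth functions $\bar\sP$ with $0\le\bar\sP\le M$ and $|\bar\sP^{(j)}|\le M_j$ for $j\ge1$. They form a convex set, compact in $C^\infty_{loc}$. Given $\bar\sP$, put $V=3\xi+\int_0^\xi\bar\sP$ and solve the linear Fokker--Planck equation
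\[
\p_\sigma q+\cL q=(Vq)',\qquad q|_{\sigma=0}=g_L .
\]
Its solution is nonnegative, has constant mass, and lies in every $H^n$. Apply \eqref{CV} at the extrema of $q,q',\dots$, starting from the bounded primitive of $q$. This shows that each $\|q^{(j)}\|_\infty$ is bounded uniformly in $\sigma$.

Set $\sP=\lambda\int_0^\infty e^{-2\sigma}q\,d\sigma$, where $\lambda>0$ is chosen so that
\begin{equation}\label{normal}
2\sP+\cL\sP-(V\sP)'=\lambda g_L,\qquad\max\big(\sP(0)/c,\ \|\sP\|_\infty/M\big)=1 .
\end{equation}
Inequality \eqref{Volterra} at $\xi=2L$ gives $\lambda\ls M$. All derivatives of $\sP$ tend to zero at infinity. Differentiate \eqref{normal} $j$ times and use \eqref{CV}:
\begin{equation}\label{Pj}
\|\sP^{(j)}\|_\infty^{4/3}\|\sP^{(j-1)}\|_\infty^{-1/3}\le C_j\Big(M+M\|\sP^{(j)}\|_\infty+\sum_{i=1}^j\|\bar\sP^{(i)}\|_\infty\|\sP^{(j-i)}\|_\infty\Big).
\end{equation}
The right side is linear in the derivatives of order $j$. So we can choose $M_1,M_2,\dots$ successively, independently of $L$, such that $\bar\sP\mapsto\sP$ preserves our set. The map is continuous, because $q$ depends continuously on $V$ and, by \eqref{decay}, the supremum in \eqref{normal} is attained on a fixed compact set. The Schauder--Tychonoff theorem gives a fixed point.

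\textbf{Step 3: $\sP(0)=c$ if $M$ is large, uniformly in $L$.}
Otherwise there are fixed points with $M\to\infty$, $\sP(0)\le c$ and $\sP(\xi_M)=M$. After a reflection, which only exchanges $k_+$ and $k_-$, we may assume $\xi_M>0$. By rearrangement, the last integral in \eqref{Volterra} is $O(M^{1/3}\mathsf H^{2/3})$. Since $\mathsf H\le V$, we get $V(\xi_M)\ls M^{-2}$. Also \eqref{Pj} gives $|\sP'|\ls M^4$ and $|\sP''|\ls M^7$. Along a subsequence, therefore,
\[
M^{-1}\sP(\xi_M+M^{-3}\,\cdot)\to q,\qquad M^2V(\xi_M+M^{-3}\,\cdot)\to\mathsf v\qquad\text{in }C^1_{loc},
\]
where $\cL q=(\mathsf vq)'$, $\mathsf v'=q$ and $0\le q\le1=q(0)$.

If $M^3\xi_M$ has a finite limit $\xi_*$, then $q$ and $\mathsf v$ both vanish at $-\xi_*$. The equation gives $\cL q(-\xi_*)=0$. This is impossible, since $\cL q<0$ at a zero of $q$.

If $M^3\xi_M\to\infty$, then $\mathsf v\ge0$ on $\R$. Hence $q$ is integrable and $\mathsf v$ is bounded on $\R^-$. Test the equation with $g(-\xi/N)$, for $N$ large. The right side is $O(N^{-1})$. Outside the support of the test function, its image under $\cL^*$ is negative. So the left side is at most
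\[
N^{-1/3}\Big(C\int_{-2N}^{-N}q-C^{-1}\int_0^1q\Big).
\]
This is a contradiction as $N\to\infty$.

\textbf{Step 4: the limit and its decay.}
Fix a large $M$ and let $L\to\infty$. We obtain a solution of the equation in \eqref{prof}, with $\sP(0)=c$, bounded derivatives, and \eqref{decay}. Suppose the bound in \eqref{prof} is known below order $j$. Differentiate $V\sP'=\cL\sP-\sP-\sP^2$ a total of $j-1$ times. Split the kernel of $\cL$ smoothly at $|x'|=|\xi|/4$, and in the far part move the derivatives onto the kernel. For large $|\xi|$ this gives
\[
|\sP^{(j)}(\xi)|\ls|\xi|^{-1/3}\sup_{|\xi'-\xi|\le|\xi|/2}|\sP^{(j)}(\xi')|+|\xi|^{-1/3-j}.
\]
Finitely many iterations give the bound at order $j$.\qed

\subsection{The linearized front}
Let $\xi=x/s^3$ and define
\[
P_0=s^{-1}\sP(\xi),\qquad H_0=\int_0^xP_0,\qquad\theta_0=s^c\exp\int_0^\xi\frac{c-\sP}{V}.
\]
The last integrand is smooth because $\sP(0)=c$, and it equals $c/(3\xi)+O(|\xi|^{-4/3})$ at infinity. These functions solve \eqref{model}, and
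\[
P_0\in S^{-1},\quad\p_tP_0\in S^{-2},\quad\theta_0\in S^c,\quad\p_t\theta_0\in S^{c-1},\quad\theta_0\approx d_0^{\,c}.
\]

\begin{lemm}\label{inverse}
There is $\gamma\in(0,\ve/2)$ for which the following equations have linear, weak-$*$ continuous solution operators, acting on sources $e$ supported in $\{d_0\le1\}$.

(i) For $e\in S^{\gamma-2}$ there is $P_1\in S^{\gamma-1}$, with $\p_tP_1\in S^{\gamma-2}$, such that
\[
\p_tP_1+(H_0P_1+H_1P_0)_x-\cL P_1=e,\qquad H_1=\int_0^xP_1 .
\]

(ii) For $e\in S^{\gamma/4-1}$ there is $\vartheta\in S^0$, with $\vartheta_t\in S^{-1}$, such that $\vartheta_t+H_0\vartheta_x=e$.
\end{lemm}
\begin{proof}
(i) Put $\sigma=\log s$ and $P_1=s^{-1}Q(\sigma,\xi)$. The equation becomes $Q_\sigma-\cA Q=g$, where $g=-s^2e$ and
\[
\cA Q=-\cL Q+VQ'+(1+2\sP)Q+\sP'\int_0^\xi Q .
\]
The drift has bounded derivatives, so the usual energy estimates show that $\cA$ generates a $C_0$ semigroup on $L^2$. The last term is a Hilbert--Schmidt operator. The quadratic form of the other terms is
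\[
-C^{-1}\|Q\|_{\dot H^{1/6}}^2-\tfrac12\|Q\|_{L^2}^2+\tfrac32\int\sP Q^2 .
\]
Since $\sP\to0$ at infinity, Rellich's theorem gives a finite rank operator $\Pi$, with range in $C_c^\infty$, such that $\langle(\cA-\Pi)Q,Q\rangle\le-\frac14\|Q\|_{L^2}^2$. Thus the essential growth bound of $e^{\sigma\cA}$ is at most $-1/4$, and $\cA$ has finitely many eigenvalues in the right half-plane \cite[IV.2.12, V.3.1]{EN}. Choose $\gamma$ different from their real parts. Let $\Pi_+$ be the spectral projection for the eigenvalues with real part larger than $\gamma$, and set
\[
Q(\sigma)=\int_{-\infty}^\sigma e^{(\sigma-\sigma')\cA}(1-\Pi_+)g\,d\sigma'-\int_\sigma^\infty e^{(\sigma-\sigma')\cA}\Pi_+g\,d\sigma'.
\]
Write $|Q|_n^2=\sum_{i+j\le n}\|(\xi\p_\xi)^i\p_\xi^jQ\|_{L^2}^2$. Since $\gamma<1/2$, we have $|g|_n\ls e^{\gamma\sigma}$. Hence $|Q|_0\ls e^{\gamma\sigma}$.

For higher derivatives, commute $(\xi\p_\xi)^i\p_\xi^j$, $i+j=n$, with $\cA-\Pi$. The commutator with $\cL$ consists of $\cL$ applied to derivatives of order less than $n$. The other commutators of order $n$ gain a factor $\langle\xi\rangle^{-1/3}$ relative to $|\cdot|_n$. For the one with $3\xi\p_\xi$, this is because it occurs only when $j\ge1$. On bounded sets we interpolate against the $\dot H^{1/6}$ dissipation. Solutions of $Q_\sigma=(\cA-\Pi)Q$ therefore satisfy
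\[
\p_\sigma|Q|_n^2\le-\tfrac12|Q|_n^2+C_n|Q|_{n-1}^2 .
\]
So this semigroup is bounded in every norm $|\cdot|_n$. Duhamel's formula with source $g+\Pi Q$ gives $|Q|_n\ls e^{\gamma\sigma}$ for our solution. By Sobolev's inequality $|\p_\xi^jQ|\ls s^\gamma\langle\xi\rangle^{-1/2-j}$, whence $P_1\in S^{\gamma-1}$. The equation bounds $\p_tP_1$.

(ii) Solve forward in $t$, with $\vartheta=0$ for $s\ge1$. For a small constant $\ve_0$, the function $s+\ve_0d_0\approx d_0$ decreases at speed at least $1/2$ along $\dot x=H_0$. So the integral of $|\p_r^le|$ along a characteristic is bounded. For $j\ge1$, the integral of $d_0^{-1-3j}$ over the past is $O(d_0^{-3j})$. The equation for $\p_x^j\p_r^l\vartheta$ has damping coefficient $jP_0\ge0$ and, by induction on $j$, a source $O(d_0^{-1-3j})$. The assertion follows.
\end{proof}

The next lemma explains the choice of $\cL$. Brackets denote the jump across $\eta=0$.

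\begin{lemm}\label{Airy}
Let $P\in S^{-1}$, $P_t\in S^{-2}$, and let $w_*,F_*\approx1$ be constants. On $\pm\eta>0$ put $\cK=\eta\p_x-w_*^2\rho_\pm^{-1}\p_\eta^2$. There is $q^\flat(t,x,\eta)$ with $\cK q^\flat=0$ for $\eta\neq0$ and
\[
[q^\flat]=-AF_*P,\qquad\rho_\pm^{-1}\p_\eta q^\flat|_{0\pm}=w_*^{-2/3}F_*\,\cL P .
\]
On each side, $|\p_x^j\p_\eta^lq^\flat|+d\,|\p_t\p_x^j\p_\eta^lq^\flat|\ls d^{-1-3j-l}$.
\end{lemm}
\begin{proof}
For $\pm\eta>0$ take
\[
\widehat{q^\flat}=\mp\frac{F_*\rho_\pm^{2/3}}{a_0}(\pm ik)^{-1/3}\widehat\cL(k)\widehat P(k)\,\frac{\mathrm{Ai}\big((\pm ik\rho_\pm/w_*^2)^{1/3}|\eta|\big)}{\mathrm{Ai}(0)}.
\]
The identities follow from Airy's equation and \eqref{symbol}. The bounds follow from Lemma \ref{mult}.
\end{proof}

\section{A priori estimate for the vorticity}\label{s4}

A \emph{front} consists of a function $P(t,x)$ on the line and a function $\theta(t,x,r)$ with $x\in\mathbb T$, both defined for $0<s\le\delta$, such that
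\begin{equation}\label{front}
P\in S^{-1},\quad P_t\in S^{-2},\quad\theta\in S^c,\quad\theta_t\in S^{c-1},\quad\theta\approx d_0^{\,c}.
\end{equation}
Put $H=\chi(x/\delta^3)\int_0^xP$ and $h=H+\int_0^r\theta\,dr'$. Then $h\in S^2$ and $h_t\in S^1$ on the \emph{layer}
\[
\Sigma=\{\eta=h(t,x,r),\ |r|\le8\}.
\]
Let $\rho^a=R(r)$ on $\Sigma$, and $\rho^a=\rho_\pm$ above and below it. We are also given a measurable function $b_*(t)\in[0,3]$, a number $\kappa_0\in[\frac12,\frac32]$, and a force $f$ with
\begin{equation}\label{force}
\operatorname{supp}f\subset\{d\le\delta\},\qquad|\p_x^j\p_\eta^lf|\le B_{j+l}\,d^{1-3j-l}.
\end{equation}
The $B_n$ are absolute constants, specified in Section \ref{s5}. In a frame with acceleration $b_*$, the operator $\cT$ is $\p_t+\eta\p_x-b_*\p_\eta$. We solve $\cT(1/w)+(w_\eta/\rho^a)_\eta=f$, that is,
\begin{equation}\label{weq}
\cP w=-w^2f\quad\text{on }\mathbb T\times\R,\qquad\cP:=\p_t+\eta\p_x-b_*\p_\eta-w^2\p_\eta\big((\rho^a)^{-1}\p_\eta\big).
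\end{equation}
The initial value, at $s=s_1$, is given in \eqref{win} below. Write $F^a=w_\eta/\rho^a$ and $b^a=wF^a$.

\begin{prop}\label{vort}
Let $A$ be small. There are $\delta>s_1>0$, depending on finitely many of the bounds in \eqref{front}, such that \eqref{weq} has a unique spatially smooth solution for $0<s\le s_1$, with the following properties.

(i) We have $|w-1|\le A$ and $|F^a|\ls1$, and $\frac14\le F^a\le2$ on $\Sigma$. Each spatial derivative of $w$ and $F^a$ is bounded by a power of $1/d$. On a box of sides $\approx(d^2,d^3,d)$ near $\Sigma$, the oscillations of $w$ and $F^a$ are $O(d^{1-\ve})$.

(ii) The functions $w,F^a$ have limits $w_*,F_*$ as $d\to0$, and $\lambda_*:=w_*^{1/3}F_*$ satisfies $|\lambda_*-\kappa_0|\le\frac12$.

(iii) Let $B(t,x)=b^a(t,x,H)$. Then, for $d_0\le\delta/2$,
\begin{equation}\label{key}
B_x-\lambda_*\cL P\in S^{\ve-2},\qquad(\p_\eta b^a)(t,x,h(t,x,r))\in S^{-\ve}.
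\end{equation}
\end{prop}

\subsection{The mass coordinate}
For small $\delta$ the layer lies in $|\eta|\le d_0/4$. Above and below it, $\int_H^\eta\rho^a=\rho_\pm(\eta-H_\pm)$, where $H_\pm-H\in S^c$ and $\p_t(H_\pm-H)\in S^{c-1}$. Define
\[
\mu=\int_H^\eta\rho^a\,d\eta'\quad(|\eta|\le d_0),\qquad\mu=\rho_\pm\big(\eta-\chi(\eta/d_0)H_\pm\big)\quad(\pm\eta\ge d_0).
\]
For the rest of this section we use the variables $(t,x,\mu)$. We evaluate $d$ and $\ell$ at $(s,x,\mu)$, which changes them by bounded factors. For functions of these variables, $g\in S^a$ means $|\p_x^j\p_\mu^lg|\ls d^{a-3j-cl}$. We write $g\in S_x^a$ if this holds for $l=0$. On $\Sigma$ we have $\mu=\int_0^rR\theta\,dr'$, so the two definitions of $S^a$ agree there. Note that $F^a=w_\mu$ for $|\eta|\le d_0$. We prescribe
\begin{equation}\label{win}
w|_{s=s_1}=1+\kappa_0\,\mathsf w(\mu).
\end{equation}
Here $\mathsf w\in C_c^\infty$ is fixed, with $\mathsf w(\mu)=\mu$ near $0$, $|\mathsf w|\le A/4$ and $|\mathsf w'|\le1$.

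In the new variables
\[
\cP=\p_t+\eta\p_x-\fa\p_\mu^2+\fb\p_\mu,\qquad\fa=w^2\mu_\eta^2/\rho^a,\qquad\fb=\cP\mu .
\]
On $\Sigma$ we have $\fa=w^2R$ and $\fb=(\p_t+h\p_x)|_r\,\mu-R(b_*+h_t+hh_x)$. Off $\Sigma$, put $\bar\eta=\mu/\rho_\pm$ and $\Phi=\chi(\bar\eta/d_0)H$. Direct differentiation gives
\begin{equation}\label{coef}
\eta-\bar\eta\in S^2,\qquad\fa\in w^2(\rho_\pm+S^1),\qquad\fb\in-\rho_\pm(b_*+\bar\eta\Phi_x+S^{c-2})+w^2(\Phi_{\bar\eta\bar\eta}+S^{c-2}).
\end{equation}
Thus $\fa$ and $\fb$ are everywhere affine in $w^2$, with coefficients in $S^0$, and $\eta_x\in S^{-1}$.

For $s>0$ the coefficients are smooth in space and bounded in time. The usual energy estimates give a unique local solution with $w-1\in H^\infty$, which continues while its spatial derivatives stay bounded. We estimate it under the hypothesis
\begin{equation}\label{boot}
|w-1|\le A,\qquad|w_\mu|\le2,\qquad|w_x|\le C_1d^{-1},
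\end{equation}
where $C_1$ will be chosen later. For small $\delta$, this implies $|\fa-1|\le CA$, and $|\eta-\mu|\le CA\ell$, with $C$ absolute. We take $A$ small enough for Lemma \ref{quoted}(i) to apply with the exponents $10$ and $p$.

\subsection{Local estimates}
The \emph{cell} at $(t_0,x_0,\mu_0)$ is
\[
Q=\{0\le t_0-t<\lambda^2,\ |x-x_0|<\lambda^3,\ |\mu-\mu_0|<\lambda\},\qquad\lambda=\tfrac1{10}d(s(t_0),x_0,\mu_0).
\]
The box $2Q$ is defined with $2\lambda$ in place of $\lambda$. Let $\langle g\rangle_{p'}$ be the supremum in $x$ of the $L^{p'}$ average of $g$ over the $(t,\mu)$ section of $2Q$.

We make two conventions. If $|\mu_0|\ge2$, we first apply the Galilean change $x\to x-\eta(\mu_0)(t-t_0)$. Apart from $w$, the coefficients do not depend on $x$ there. Also, we extend $w$ to $s>s_1$ by its initial value, which adds a source in $S^0$ to \eqref{weq}.

\begin{lemm}\label{local}
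Assume \eqref{boot}. The constants below may depend on $C_1$.

(i) Suppose $\fa,\fb\in S^0$ and $\cP\varphi=g$, and let the $x$-derivatives of $\varphi$ lie locally in $W^{2,1}_\infty$. Then for $p'\in\{10,p\}$,
\[
\sup_Q\lambda^{3n}\big(|\p_x^n\varphi|+\lambda|\p_x^n\varphi_\mu|\big)\ls\sup_{2Q}|\varphi|+\sum_{j\le n+1}\lambda^{2+3j}\langle\p_x^jg\rangle_{p'} .
\]

(ii) For each $x$, the functions $w$ and $w_\mu$ are parabolically H\"older continuous in $(t,\mu)$ with exponent $1-3/p$, uniformly in $x$. Their oscillation on a cell is $O(d^{1-\ve})$. Moreover
\begin{equation}\label{wS}
w_x\in S^{-1-\ve},\qquad w_{x\mu}\in S^{-2-\ve},\qquad w_{\mu\mu}\in S^{-\ve}.
\end{equation}
In particular $\fa,\fb\in S^0$.
\end{lemm}
\begin{proof}
(i) Rescale to $\lambda=1$, and put $\varphi_j=\p_x^j\varphi$. Suppose that $\varphi_0,\dots,\varphi_{j-1}$ have been bounded in $L^\infty$. Let $N$ denote any multiple of the right side of the assertion.

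Fix $x$ and treat $\eta\p_x$ as a source. Lemma \ref{quoted}(i) bounds $\varphi_0,\dots,\varphi_{j-1}$ in $W^{2,1}_{p'}$ by $C\sup|\varphi_j|+N$. Now $\cP\varphi_j-\p_x^jg$ is a combination, with bounded coefficients, of $\varphi_i$ for $i\le j$, and of $\p_\mu\varphi_i$ and $\p_\mu^2\varphi_i$ for $i<j$. So $\cP\varphi_j$ obeys the same bound in $L^{p'}$.

In the variables $(t,x,\eta)$, the operator $\cP$ has divergence form with a bounded drift. The rescaled change of variables is uniformly bi-Lipschitz. Lemma \ref{quoted}(ii) therefore bounds a H\"older seminorm of $\varphi_j$ by $C\sup|\varphi_j|+N$. Interpolate between this seminorm and $\sup|\varphi_{j-1}|$. On nested boxes of sizes $\varsigma<\varsigma'$ we get
\[
\sup_{\varsigma Q}|\varphi_j|\le\tfrac12\sup_{\varsigma'Q}|\varphi_j|+(\varsigma'-\varsigma)^{-C}N .
\]
The standard iteration removes the first term on the right. This completes the induction up to $j=n+1$. The $W^{2,1}_{p'}$ bound then controls $\p_\mu\varphi_n$ in $L^\infty$.

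(ii) By \eqref{boot}, the term $\eta w_x$ is bounded. Apply Lemma \ref{quoted}(i) for fixed $x$, on boxes of a fixed size. This gives the H\"older assertion. Together with the bound on $w_x$, it gives on each $2Q$ an affine function $\mathsf l(\mu)$, of bounded slope, such that $\varphi=w-\mathsf l=O(\lambda^{2-3/p})$.

We run the induction of (i) for $\cP\varphi=-w^2f-\fb\,\mathsf l'$, with $p'=p$. The coefficients and the source now depend on $w$. The step $j=1$ is supplied by \eqref{boot}. At step $j\ge2$, the only derivative of $w$ not yet controlled is $\varphi_j$. It occurs linearly, with a coefficient already bounded in $L^p$. So the argument is unchanged, and all rescaled $\varphi_j$ are $O(\lambda^{2-3/p})$ in $W^{2,1}_p$.

Next commute with $Z=\lambda^{c-1}\p_\mu$, in rescaled variables. Functions in $S^0$ have bounded $Z$-derivatives. Moreover, $Z^{l+1}\varphi_j$ is controlled in $L^\infty$ by the $W^{2,1}_p$ norm of $Z^l\varphi_j$. Induction on $l$, using Lemma \ref{quoted}(i) alone, gives the same bound for all $Z^l\varphi_j$. Each step uses one more $x$-derivative.

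Finally apply the parabolic Sobolev inequality at scale $\lambda^{c-1}$. It bounds $Z^l\p_\mu^2\varphi_j$ in $L^\infty$ at the cost of a factor $\lambda^{-3(c-1)/p}$. The total loss is $\lambda^{-3c/p}\le\lambda^{-\ve}$, which proves \eqref{wS} and the oscillation bound.
\end{proof}

\subsection{Weighted $L^\infty$-estimate}

\begin{lemm}\label{barrier}
Assume \eqref{boot}, and let $a\in\{1,1-\ve\}$. Let $\varphi$ decay as $|\mu|\to\infty$. Suppose that $|\varphi|\le C_2$ at $s=s_1$ and
\[
|\cP\varphi|\le C_3d^{-a-2}+C_4\big(d^{-2-\ve}+d^{-3-\ve}\mathbf 1_\Sigma\big).
\]
Then $|\varphi|\le C(1+C_3)d^{-a}+C_2+C's_1$. Here $C$ is independent of $C_1,\dots,C_4$, and $C'$ is independent of $C_2$ and $s_1$.
\end{lemm}
\begin{proof}
The Kolmogorov kernel $\Gamma(\tau,x,\mu)=\tau^{-2}\exp(-\mu^2/\tau+3x\mu/\tau^2-3x^2/\tau^3)$ solves $\Gamma_\tau+\mu\Gamma_x=\Gamma_{\mu\mu}$. Put
\[
W=\int_0^\infty\tau^{1-a/2}\,\Gamma(\tau+s^2,x,\mu)\,d\tau .
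\]
Integration by parts gives
\[
(\mu\p_x-\p_\mu^2)W=\big(1-\tfrac a2\big)\int_0^\infty\tau^{-a/2}\,\Gamma(\tau+s^2,x,\mu)\,d\tau .
\]
By homogeneity and positivity, $W\approx\ell^{-a}$ and the last expression is $\approx\ell^{-a-2}$. The rest of $\cP W$ is $O(A\ell^{-a-2})+O(\ell^{-a-1})$, where the first constant is independent of $A$. For small $A$, and then small $\delta$, we get $\cP W\gtrsim\ell^{-a-2}$ on $\ell\le2\delta$.

To treat the layer, let $W^\sharp=-\ell^{c-3-\ve}(\ell^{2c}+\mu^2)^{1/2}$. With $\varsigma=\ell^c$,
\[
\p_\mu^2(\varsigma^2+\mu^2)^{1/2}=\frac{(\varsigma-\mu\varsigma_\mu)^2}{(\varsigma^2+\mu^2)^{3/2}}+O(\ell^{c-2}).
\]
Since $|\mu|\ls\varsigma$ on $\Sigma$ and $c-2\ge\ve$, it follows that
\[
|W^\sharp|\ls1,\qquad\cP W^\sharp\ge C^{-1}\ell^{-3-\ve}\mathbf 1_\Sigma-C\ell^{-2}\qquad(\ell\le2\delta).
\]
Consider
\[
\Psi=C(1+C_3)\chi(\ell/\delta)W+CC_4\chi(\ell/\delta')W^\sharp+C_2+C'(s_1-s).
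\]
If $\delta'$ is small, then $\Psi\ge C_2$ everywhere, and $\cP\Psi\ge|\cP\varphi|$ for $\ell\le\delta'$. A large $C'$ extends the latter inequality to $\ell\ge\delta'$. The comparison principle for $\cP$, in its divergence form, gives $|\varphi|\le\Psi$.
\end{proof}

\subsection{Proof of Proposition \ref{vort}}
The function $q=w_x$ vanishes at $s=s_1$ and satisfies
\begin{equation}\label{qeq}
\cP q=-\eta_xq+\fa_xw_{\mu\mu}-\fb_xw_\mu-(w^2f)_x .
\end{equation}
We have $\fa_x=O(d^{-2})$ off $\Sigma$ and $\fa_x=O(d^{-3})$ on $\Sigma$. Also $|\fb_x|\le Cd^{-3}+CC_1d^{-1}$, with $C$ independent of $C_1$. So Lemma \ref{barrier} applies with $a=1$, $C_2=0$, and $C_3$ independent of $C_1$. Choosing $C_1$ large and then $s_1$ small, we get $|w_x|\le C_1/(2d)$.

By Lemma \ref{local}(ii), $w$ and $w_\mu$ differ from their initial values by $O(s_1^{1/3})$. Thus \eqref{boot} is strictly improved. The solution therefore exists for $0<s\le s_1$, and (i) holds.

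To compare a point $(t,x,\mu)$ with the origin, first move in $\mu$ to $\mu=d$, then in $x$ to $x=0$, and then in $(t,\mu)$ to $(0,0)$. Lemma \ref{local}(ii) shows that the limits $w_*,F_*$ exist and that
\begin{equation}\label{holder}
w-w_*\in S_x^{1/3},\qquad w_\mu-F_*\in S_x^{1/3}.
\end{equation}
Since $w_*=1+O(s_1^{1/3})$ and $F_*=\kappa_0+O(s_1^{1/3})$, we have (ii). The second assertion in \eqref{key} follows from $\p_\eta b^a=R\,\p_\mu(ww_\mu)$ and \eqref{wS}.

For the first assertion, take $q^\flat$ from Lemma \ref{Airy} and put
\[
q_0=q^\flat(t,x,\bar\eta)+\rho_\pm F_*\Phi_x\qquad(\pm\mu>0,\ \bar\eta=\mu/\rho_\pm).
\]
Near the origin, the interface conditions in that lemma say exactly that $q_0$ and $\p_\mu q_0$ are continuous at $\mu=0$. Let $\cK$ act in $(x,\bar\eta)$. Off $\Sigma$, the relations \eqref{coef} and \eqref{holder} give
\[
\fb\in-\rho_\pm(b_*+\cK\Phi)+S_x^\ve .
\]
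By \eqref{qeq} and \eqref{wS}, it follows that $\cP q\in\rho_\pm F_*\cK\Phi_x+S_x^{\ve-3}$ there. On the other hand,
\[
\cK q_0=\rho_\pm F_*\cK\Phi_x,\qquad(\cP-\cK)q_0\in S_x^{\ve-3}\quad\text{off }\Sigma .
\]
Hence $\varphi=q-\chi(2\ell/\delta)q_0$ satisfies $\cP\varphi\in S_x^{\ve-3}$ off $\Sigma$, and $\cP\varphi\in S_x^{-3-\ve}$ on $\Sigma$. Lemma \ref{barrier} gives $|\varphi|\ls d^{\ve-1}$.

The layer fills a fraction $O(d^{c-1})$ of each section of a cell, and $(c-1)/10\ge2\ve$. Therefore $\langle\p_x^j\cP\varphi\rangle_{10}\ls d^{\ve-3-3j}$. Lemma \ref{local}(i) now gives $\varphi_\mu\in S_x^{\ve-2}$. At $\mu=0$,
\[
B_x=wq_\mu+qw_\mu\in w_*\p_\mu q_0+S^{\ve-2}=\lambda_*\cL P+S^{\ve-2}.
\]
This proves the proposition.\qed

\section{Correction of the approximate solution}\label{s5}

We place the objects of Section \ref{s4} in $\Omega$. Let $X''=b_*$, $X(0)=0$ and $X'(0)=2$. The variables $(x,\eta)$ used above are identified with $(x-X(t),Y-X'(t))$. Put $m^a=1+\chi(2\eta)(1/w-1)$, and define $F^a$ on $\Omega$ by
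\begin{equation}\label{approx}
m^a_Y-\kappa m^a+\rho^a(m^a)^2F^a=0,\qquad\text{so that}\qquad\cT m^a+F^a_Y=f+\cR_1 .
\end{equation}
For $|\eta|\le\frac12$ this agrees with the earlier $F^a$. The error $\cR_1$ vanishes there and near the wall. It is $O(\langle Y\rangle^{-2})$ together with its spatial derivatives. Near the wall, $m^a=1$ and $F^a=0$.

On $\Sigma$ put $\tilde b=b_*+h_t+hh_x$ and $\tilde D=\cT+\tilde b\,\p_Y$. Then $\tilde Dr=0$ and $r_Y=1/\theta$. By \eqref{front},
\begin{equation}\label{layer}
|\tilde b_Y|+d\,|\tilde b_x|+|\tilde D\log\theta|\ls d^{-1},\qquad|\tilde Dd|\ls1 .
\end{equation}

We now define the damping. For dyadic $\lambda\le\delta/8$, let $\chi_\lambda=\chi(\ell/\lambda)-\chi(2\ell/\lambda)$. Let $j_\lambda$ be a standard mollifier in $(x,\eta)$ at the scales $(\lambda^3,\lambda)/|\log\lambda|$. Set
\[
\cD\psi=\sum_\lambda\lambda^{-2}\Lambda_\lambda\,j_\lambda*(\chi_\lambda\psi),\qquad\Lambda_\lambda=\log|\log\lambda| .
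\]
By the Cauchy--Schwarz inequality, there are absolute constants $B_n$ such that
\begin{equation}\label{Dforce}
\|d^{-6}\psi\|_{L^\infty_tL^2}\le1\quad\Longrightarrow\quad\cD\psi\text{ satisfies \eqref{force}.}
\end{equation}

Let $\upsilon(Y)$ be smooth and positive for $Y>0$, equal to $Y$ near $0$, and equal to $1$ for $Y\ge\frac12$. With $\p^\alpha=\p_x^{\alpha_1}\p_Y^{\alpha_2}$, define
\[
\|g\|_{H^n_K}=\sum_{|\alpha|\le n}\big\|d^{-K}\upsilon^{(\alpha_2-1)_+}\p^\alpha g\big\|_{L^2(\Omega)} .
\]
The one-dimensional Sobolev inequalities in $x$ and $Y$ give $H^n_K\cdot H^n_{K'}\subset H^n_{K+K'-10}$ for $n\ge9$. We work on $I=[-s_0,-s_*]$, where $0<s_*<s_0$, and write
\[
\|(\psi,G,z)\|_{n,K}=\|(\psi,z)\|_{L^\infty(I;H^n_K)}+\|G\|_{L^2(I;H^n_K)} .
\]

\begin{prop}\label{correct}
Let $\cR$ be a flat function on $\Sigma$. There are $K_0\ge100$ and arbitrarily small $s_0>0$ such that, for every $s_*\in(0,s_0)$, the system
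\begin{equation}\label{nonlin}
\left\{\begin{aligned}
&\cT\psi+G_Y+\cD\psi=-\cR_1,\\
&m_Y-\kappa m+R(r+z)m^2F=0,\qquad m=m^a+\psi,\quad F=F^a+G,\\
&\tilde Dz+\beta z_Y+\beta/\theta=0,\qquad\beta=\chi(r/2)\big(\cR+F/m-F^a/m^a\big),\\
&\psi|_{t=-s_0}=0,\qquad z|_{t=-s_*}=0,\qquad G|_{Y=0}=0
\end{aligned}\right.
\end{equation}
has a unique solution with $\|(\psi,G,z)\|_{10,K_0}\le s_0^{1/4}$. All its norms $\|\cdot\|_{n,K}$ are bounded independently of $s_*$. The constants depend only on the bounds for the front and for $\cR$.
\end{prop}

Here $z$ is supported in $|r|\le4$, and $R(r+z)$ means $\rho_\pm$ off $\Sigma$.

\subsection{Weighted estimates for the linear system}
For $\tau\in[0,1]$, and with the boundary conditions of \eqref{nonlin}, consider
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\cT\psi+G_Y+\cD\psi=g_1,\\
&\psi_Y+a_1\psi+a_2G+\tau(m^a)^2F^aR'z=g_2,\\
&(\tilde D+\beta\p_Y)z+\tau\frac{\chi(r/2)}{\theta}\Big(\frac G{m^a}-\frac{F^a\psi}{(m^a)^2}\Big)=g_3 .
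\end{aligned}\right.
\end{equation}
Here $a_1=2\rho^am^aF^a-\kappa$ is bounded and $a_2=\rho^a(m^a)^2\approx1$. The function $\beta$ is given. We assume that $\beta$ and $g_3$ are supported in $|r|\le4$, that $g_2|_{Y=0}=0$, and that
\begin{equation}\label{beta}
|\beta|+|\nabla\beta|\le C_*d^{20}.
\end{equation}

Choose $\ve_0>0$ so that $\mathsf d=s+\ve_0d\approx d$ satisfies $(\tilde D+\beta\p_Y)\mathsf d\le-\frac12$ on $\Sigma$. We use the weights
\[
\omega_\alpha=e^{Ms(1-\chi(2\eta))}\,\mathsf d^{\,2\alpha_1-2K}\upsilon^{2(\alpha_2-1)_+},\qquad\varpi=R'\theta+d^5 .
\]
Write $\psi_\alpha=\p^\alpha\psi$, and similarly for $G$ and $z$. With sums over $|\alpha|=n$, put
\begin{gather*}
\cG^2=\sum\iint\omega_\alpha G_\alpha^2,\qquad\cZ^2=\sum\iint\omega_\alpha\frac\varpi dz_\alpha^2,\qquad\Psi^2=\sum\iint\omega_\alpha\frac{\psi_\alpha^2}{d^2},\\
\cN_n^2=\cG^2+\cZ^2+\Psi^2+\sup_t\sum\int\omega_\alpha d^{10}(\psi_\alpha^2+z_\alpha^2),\qquad\cS_n^2=\sum\iint\omega_\alpha|g_\alpha|^2 .
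\end{gather*}
Here $g_\alpha=\p^\alpha(g_1,g_2,g_3)$, except that we subtract from its third component the terms of $\p^\alpha(\beta z_Y)$ with at least two derivatives on $\beta$.

\begin{lemm}\label{energy}
For each $n$ there is $C_n$ such that, for all large $K$ and a suitable $M=M(n,K)$,
\[
\cN_n\le C_0\cS_n+C_{n,K}\cE_n,
\]
where
\[
\cE_0=\|\psi\|_{L^2(I\times\Omega)},\qquad\cE_n=\|(\psi,G,z,g)\|_{L^2(I;H^{n-1}_{K+C_n})}\quad(n\ge1).
\]
The constant $C_0$ is independent of $n$ and $K$. No constant depends on $\tau$, $s_0$ or $s_*$.
\end{lemm}
\begin{proof}
\textbf{Step 1: commutators.}
Apply $\p^\alpha$ to \eqref{lin}. All derivatives of the background are bounded by powers of $1/d$. So the commutators with fewer than $n$ derivatives on the unknowns are controlled by $\cE_n$, unless they have been included in $g_\alpha$. For $n\ge1$, the term $\p^\alpha\cD\psi$ is also controlled by $\cE_n$.

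The commutators of order $n$ come from first derivatives of $U$, $\tilde b$ and $\beta$. By \eqref{layer} and the factor $\mathsf d^{2\alpha_1}$, they have relative size $C_n/d$ in our weights.

\textbf{Step 2: the cancellation.}
Average the values of $((m^a)^3F^a)^{-1}$ with a partition of unity on the cells meeting $\Sigma$, and use the value $1$ on the other cells. By Proposition \ref{vort}(i), this gives a function $\Xi\approx1$ with
\[
|\cT\Xi|\ls d^{-2},\qquad|\Xi_Y|\ls d^{-1},\qquad|\Xi(m^a)^3F^a-1|\ls d^{1-\ve}\ \text{ on }\Sigma .
\]
Multiply the first differentiated equation by $\omega_\alpha\Xi\psi_\alpha$, and the third by $-\omega_\alpha\varpi z_\alpha$. Add and integrate. Both terms at the ends of $I$ are nonnegative, because $\psi$ vanishes initially and $z$ vanishes finally.

Integrate the term with $\p_YG_\alpha$ by parts, and insert the second equation. This produces $\iint\omega_\alpha\Xi a_2G_\alpha^2$. There is no wall term: at $Y=0$ we have $G_\alpha=0$ if $\alpha_2=0$, $\psi_\alpha=0$ if $\alpha_2=1$, and $\omega_\alpha=0$ otherwise. When $\alpha_2\ge2$, differentiating $\upsilon$ produces $\psi_\alpha/\upsilon$. By the second equation, this is controlled by $\cE_n$.

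The two terms containing $R'G_\alpha z_\alpha$ add up to
\[
\tau\iint\frac{\omega_\alpha}{m^a}\big(\Xi(m^a)^3F^a-1\big)R'G_\alpha z_\alpha .
\]
Since $R'\ls d^{(1-c)/2}(\varpi/d)^{1/2}$ and $(3-c)/2\ge\ve$, this is $O(\cG\cZ)$. The same bound on $R'$ shows that the term with $R'\psi_\alpha z_\alpha$ is $O(\Psi\cZ)$. The part $d^5$ of $\varpi$ contributes $O((\cG+\Psi)\cZ)$.

The transport of $\omega_\alpha$ in the third equation gives a positive term $\gtrsim K\cZ^2$. The transport of $\varpi$ and the divergence of the velocity field give $O(\cZ^2)$, by \eqref{layer}, \eqref{beta} and $\tilde Dr=0$.

The supremum in $\cN_n$ is estimated by testing the first and third equations separately, with the weight $\omega_\alpha d^{10}$, on $[-s_0,t]$ and $[t,-s_*]$ respectively. With this weight each coupling term is $O((\cG+\Psi)\cZ)$ by itself. We add a small fixed multiple of these inequalities.

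Split $\Psi^2=\Psi_{in}^2+\Psi_{out}^2$ according to whether $|\eta|\le1$ or $|\eta|>1$. For $K$ large in terms of $n$, the term $K\cZ^2$ absorbs all other multiples of $\cZ^2$. We obtain
\begin{equation}\label{step2}
C_0^{-1}(\cN_n^2+M\Psi_{out}^2)+\mathbf 1_{n=0}\iint\omega_0\Xi\psi\,\cD\psi\le C_0\cS_n^2+C_{n,K}\Psi^2+C_{n,K,M}(\Psi_{in}^2+\cE_n^2).
\end{equation}
Choose $M$ so large that $\Psi_{out}$ is absorbed.

\textbf{Step 3: absorption of $\Psi_{in}$.}
Take a cell of size $\lambda$ meeting $|\eta|\le1$. Rescale it to unit size, and localize $\lambda^{-1}\psi_\alpha$ to it. We extend this function by zero for $t<-s_0$.

The first equation bounds its transport derivative in $L^2_{t,x}H^{-1}_\eta$. The second bounds its $\eta$-derivative in $L^2_{t,x}L^1_\eta$, because
\[
\frac1\lambda\int R'|z_\alpha|\,d\eta\le\Big(\frac1\lambda\int\frac{R'\theta}\lambda z_\alpha^2\,d\eta\Big)^{1/2}\Big(\int\frac{R'}\theta\,d\eta\Big)^{1/2},\qquad\int\frac{R'}\theta\,d\eta=A .
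\]
Lemma \ref{aver} therefore bounds its $L^2_tH^{1/20}$ norm by the contribution of the neighboring cells to $\cG$, $\cZ$, $\Psi$, $\cS_n$ and $\cE_n$. When $n=0$, the term $\cD\psi$ introduces an extra factor $\Lambda_\lambda$.

If $n\ge1$, interpolate between $H^{1/20}$ and $H^{-1}$, and sum over the cells. For every $\ve'>0$ we get $\Psi_{in}\le\ve'(\cN_n+\cS_n)+C\cE_n$. This proves the lemma for $n\ge1$.

If $n=0$, replace $j_\lambda*$ by the identity in the damping term of \eqref{step2}. What remains is
\[
\gtrsim\sum_\lambda\Lambda_\lambda\iint\omega_0\,d^{-2}\chi_\lambda\psi^2 .
\]
At scale $\lambda$, the error is at most $C_K\Lambda_\lambda^2|\log\lambda|^{-1/20}$ times the local part of $\cG^2+\cZ^2+\Psi^2+\cS_0^2$. As $\lambda\to0$, this factor tends to zero while $\Lambda_\lambda\to\infty$. So both the error and $\Psi_{in}^2$ are absorbed below some scale $\lambda_K$. Above that scale, both are bounded by $C_K\cE_0^2$.
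\end{proof}

\subsection{Proof of Proposition \ref{correct}}
\textbf{Step 1: the linear problem.}
Fix a large $K$. Since $\cE_0\le C_Ks_0^{1/2}\cN_0$, we have $\cN_0\ls\cS_0$ for small $s_0$. Induction in Lemma \ref{energy} gives a number $C^\sharp$, independent of $K$, with the following property. For $K_0=K-C^\sharp$ and $n=9,10$,
\begin{equation}\label{linest}
\|(\psi,G,z)\|_{n,K_0}\ls\|g\|_{L^2H^n_K}+\|\beta\|_{L^2H^{10}_{K_0/2}}\|z\|_{L^\infty H^n_{K_0}} .
\end{equation}
The last term is absorbed when $\beta$ is small in the indicated norm.

For $\tau=0$, system \eqref{lin} decouples into a forward degenerate parabolic Neumann problem and a backward transport equation. The first is solved by adding a vanishing viscosity in $x$, and the second by characteristics. Since $s_*>0$, the terms containing $\tau$ are bounded operators from the solution space to the source space. The method of continuity therefore solves \eqref{lin} for $\tau=1$. Lemma \ref{energy} gives the same conclusion at every order $n$ when $\beta$ and $g$ have that regularity.

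\textbf{Step 2: iteration.}
System \eqref{nonlin} is \eqref{lin} with $\tau=1$ and
\[
g_1=-\cR_1,\qquad g_2=N_2,\qquad g_3=-\theta^{-1}\chi(r/2)(\cR+N_3).
\]
The terms $N_2,N_3$ are smooth functions of $(\psi,G,z)$. They are at least quadratic, and affine in $G$. The derivatives of their coefficients are bounded by powers of $1/d$. At the wall, $N_2$ vanishes when $G$ does.

Start from zero, and evaluate $\beta,N_2,N_3$ at the previous iterate. By flatness, the terms with $\cR_1$ and $\cR$ are $O(s_0^{1/2})$ in $L^2H^{10}_K$. If $K$ is large, the product rule bounds the quadratic terms in that space by $C\|(\psi,G,z)\|_{10,K_0}^2$. So \eqref{linest} preserves the ball of radius $s_0^{1/4}$.

On $\Sigma$, the second equation of \eqref{lin} expresses $G$ through $\psi_Y,\psi,z$ and $N_2$. It therefore bounds nine derivatives of $G$ uniformly in time, with a fixed loss of weight. This preserves \eqref{beta}, with $C_*$ determined by $\cR$. Finally, \eqref{linest} with $n=9$ shows that differences contract. This gives existence and uniqueness.

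\textbf{Step 3: higher norms.}
Suppose the iterates are bounded in $\|\cdot\|_{10,K'}$, with $K'\ge K_0$. Then the sources are bounded with weight index $2K'-C$. Apply Lemma \ref{energy}, now simply using that $\cE_0$ is bounded. It bounds the iterates in $\|\cdot\|_{10,2K'-C-C^\sharp}$. Repeating this reaches every weight, without decreasing $s_0$.

Let $n\ge11$, and suppose that all weights have been reached at order $n-1$. Consider a term of $g_\alpha$ in which all of $\p^\alpha$ falls on one factor of the previous iterate. It contains another factor among $\psi,z,z_Y,G$, with a coefficient independent of $n$. This other factor is $O(s_0^{1/4}d^{K_0-10})$, in $L^\infty$ for the first three and in $L^2_tL^\infty$ for $G$. In the last case we use the supremum in $\cN_n$. So these terms contribute at most $Cs_0^{1/4}\cN_n^{old}$ to $\cS_n$, with $C$ independent of $n$ and of the weight.

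By Sobolev's inequality, the remaining terms contribute at most $C_{n,K'}(1+\cN_n^{old})^{1/2}$. Since $C_0$ is independent of $n$ and $K'$, one choice of $s_0$ gives
\[
\cN_n^{new}\le\tfrac12\cN_n^{old}+C_{n,K'}
\]
for all $n$ and all large $K'$. The iterates, and hence their limit, are bounded in every norm.\qed

\section{Existence and uniqueness of the blow-up solution}\label{s6}

\subsection{The fixed point}
\textbf{Step 1: smoothing.}
Let $k_0$ be an integer larger than the total fixed loss in Sections \ref{s3} and \ref{s4}, and larger than the number of derivatives needed to choose $\delta$ and $s_1$. Put $\nu=\gamma/(2k_0)$.

We define an operator $J$ at each fixed time. Decompose $e$ by a dyadic partition of unity in $d_0$. Convolve the piece with $d_0\approx\lambda$ at scale $\lambda^{3+\nu}$ in $x$ and $\lambda^\nu$ in $r$, using a Schwartz kernel whose Fourier transform is $1$ near $0$. Multiply by a cutoff to $d_0\approx\lambda$ that equals $1$ on the support of the piece, and sum. The usual mollifier estimates give
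\begin{equation}\label{J}
\|Je\|_{a-\gamma/2,\,n+k_0}\ls\|e\|_{a,n},\qquad\|e-Je\|_{a+\nu i,\,n}\ls\|e\|_{a,n+i}\quad(i\ge0).
\end{equation}
In particular, $e-Je$ is flat whenever $e\in S^a$.

\textbf{Step 2: the map.}
Let $\mathcal C$ be the set of tuples $(e_1,e_2,b_*,\kappa_0,f)$ with the following properties. The last three entries are as in Section \ref{s4}. The functions $e_1(t,x)$ and $e_2(t,x,r)$ are supported in $d_0\le2d_1$, with $|r|\le8$ for $e_2$, and
\[
\|e_1\|_{3\gamma/2-2,\,n}+\|e_2\|_{3\gamma/4-1,\,n}\le M_n\quad(n\ge0),\qquad M_0=1 .
\]
This set is convex. It is compact and metrizable in the weak-$*$ topology.

Given such a tuple, apply Lemma \ref{inverse} to $Je_1$ and $Je_2$ to obtain $P_1$ and $\vartheta$. Set
\[
P=P_0+P_1,\qquad\theta=\chi(x/\delta^3)\,\theta_0e^\vartheta+\big(1-\chi(x/\delta^3)\big)\delta^c .
\]
This is a front. By \eqref{J}, the bounds needed to choose $\delta$ and $s_1$ depend only on $M_0$, and not on $\delta$ or $d_1$. Fix $\delta$ and $s_1$, and let $w$ be given by Proposition \ref{vort}. For small $d_0$ define
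\[
E_1=B_x-\lambda_*\cL P-(H_1P_1)_x,\qquad E_2=\p_\eta b^a-(h-H_0)\,\p_x\log\theta-(h-H_0)_x .
\]
By \eqref{key}, and since $2\gamma\le\ve\le c-2$, we have $E_1\in S^{2\gamma-2}$ and $E_2\in S^{\gamma-1}$. Put
\[
e_1'=\chi(d_0/d_1)E_1,\qquad e_2'=\chi(d_0/d_1)\chi(r/4)E_2,\qquad b_*'(t)=B(t,0),\qquad\kappa_0'=1+\kappa_0-\lambda_* .
\]
Here primes denote the new values. By Proposition \ref{vort}, $b_*'\in[0,3]$ and $\kappa_0'\in[\frac12,\frac32]$.

The seminorms of order zero of $(e_1',e_2')$ are $O(d_1^{\gamma/4})$. We fix $d_1\ll s_1$ so that their sum is at most $1$. By the choice of $k_0$, the seminorms of order $n\ge1$ are bounded in terms of $M_{n-1}$. This defines $M_n$ recursively.

It remains to define $f'$. On $\Sigma$ let
\[
\cR=\chi\Big(\frac{2d_0}{d_1}\Big)\Big(\int_0^x(e_1-Je_1)\,dx'+\int_0^r\theta\,(e_2-Je_2)\,dr'\Big)+\Big(1-\chi\Big(\frac{2d_0}{d_1}\Big)\Big)(b^a-\tilde b).
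\]
This function is flat, uniformly on $\mathcal C$. Fix a small $s_0<s_1$ as in Proposition \ref{correct}, and any $s_*\in(0,s_0)$. Let $(\psi,G,z)$ solve \eqref{nonlin}. Put $f'=\cD\psi$ on $I$, and $f'=0$ at other times. By \eqref{Dforce}, we have defined a map of $\mathcal C$ into itself.

This map is continuous. Along a convergent sequence in $\mathcal C$, the functions $h$ and their spatial derivatives converge locally uniformly for $s>0$, and their time derivatives converge weak-$*$. The curves $X$ converge in $C^1$. By the uniform bounds and the equations, along a subsequence $w,\psi,z$ converge strongly on compact sets and $G$ converges weakly. The weakly convergent quantities enter the equations affinely. So the limits solve the limiting problems, and these have unique solutions. Finally, $\lambda_*$ converges by \eqref{holder}.

The Schauder--Tychonoff theorem gives a fixed point.

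\textbf{Step 3: a fixed point is an exact solution.}
At a fixed point, $\lambda_*=1$. Since $h(t,0,0)=0$, the difference $b^a-\tilde b$ vanishes at $(x,r)=(0,0)$. Let $d_0\le d_1$ and $|r|\le4$. The equations for $P_0,P_1,\theta_0,\vartheta$ give
\begin{align*}
\p_x(b^a-\tilde b)|_{r=0}&=B_x-P_t-(HP)_x=e_1-Je_1,\\
\p_r(b^a-\tilde b)&=\theta\,\p_\eta b^a-\theta_t-(h\theta)_x=\theta\,(e_2-Je_2).
\end{align*}
Hence $\cR=b^a-\tilde b$ on all of $|r|\le4$, and $\beta=F/m-\tilde b$ on $|r|\le2$. There, the third equation of \eqref{nonlin} reads
\[
\big(\cT+(F/m)\p_Y\big)(r+z)=0 .
\]
Since $|z|<\frac12$, the density $\rho=R(r+z)$ is locally constant outside $|r|\le\frac32$. So it solves the transport equation in \eqref{Crocco} everywhere.

Finally, $f=\cD\psi$ on $I$. Adding \eqref{approx} to the first equation of \eqref{nonlin} gives $\cT m+F_Y=0$. Thus $(m,F,\rho)$ solves \eqref{Crocco} on $I$.

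\subsection{Existence and blow-up for the original system}
All bounds are independent of $s_*$. Letting $s_*\to0$ along a subsequence gives a solution of \eqref{Crocco} on $[-s_0,0)$ with the same structure and the same bounds.

Away from the wall this solution is smooth in space, hence in time by the equations. Near the wall it solves
\[
m_t-\p_Y\Big(\frac{m_Y}{\rho_-m^2}\Big)=-Ym_x,\qquad m_Y|_{Y=0}=0,\qquad m|_{t=-s_0}=1,
\]
and all $\p_x^jm$ are bounded. Treat $x$ as a parameter, and apply one-dimensional parabolic regularity \cite{LSU} to this equation and its $x$-derivatives. This gives smoothness up to the wall, uniformly up to $t=0$. In particular, $m\approx1$ and $F$ is bounded on $[-s_0,0)\times\Omega$.

Return to the physical variables by \eqref{back}, and shift time so that $T_*=s_0$. Since $y\approx Y$, $\p_yu=U'/m$ and $\p_y^2u=\rho FU'/m$, assertion (ii) of Theorem \ref{main} follows.

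At the initial time, $m=1$ for $|\eta|\ge1$. Thus $u_0=y$ and $\rho_0=\rho_-$ near the wall. For large $y$ we have $\rho_0=1$ and $u_0=U(y-y_0(x))$, with $y_0$ smooth. Hence $|\p_x^j\p_y^{l+1}u_0|\ls\langle y\rangle^{-3-l}$ for all $j,l$. This gives (i).

On the layer,
\[
\p_y\rho=m^{-1}R'(r+z)\,(\theta^{-1}+z_Y),
\]
and $\p_y\rho=0$ elsewhere. Since $\theta\approx d_0^{\,c}\ge s^c$ and $z_Y$ is bounded, $|\p_y\rho|\ls s^{-c}$. On the line $x=X(t)$, the density passes from $\rho_-$ to $\rho_+$ between $r=-2$ and $r=2$. This segment has length $\approx s^c$ and lies near $Y=2$. This proves (iii).

\subsection{Uniqueness}
Consider two regular monotone solutions with the same data. They give solutions $(m_i,F_i,\rho_i)$ of \eqref{Crocco} with $m_i,\rho_i\approx1$, and with $F_i$ and $\p_Y\rho_i$ bounded. Let $(\hat m,\hat F,\hat\rho)$ be their difference. Then
\begin{gather*}
\cT\hat m+\hat F_Y=0,\qquad\hat m_Y=-\rho_2m_2^2\hat F+O(|\hat m|+|\hat\rho|),\\
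\cT(m_2\hat\rho^2)+\p_Y(F_2\hat\rho^2)=O\big((|\hat F|+|\hat m|)|\hat\rho|\big).
\end{gather*}
Multiply the first equation by $2e^{-Y}\hat m$ and the last by $e^{-Y}$. Integrating, and using $F_i|_{Y=0}=0$, we get
\[
\frac d{dt}\int e^{-Y}(\hat m^2+m_2\hat\rho^2)+C^{-1}\int e^{-Y}\hat F^2\le C\int e^{-Y}(\hat m^2+m_2\hat\rho^2).
\]
Gronwall's inequality gives (iv). The proof of Theorem \ref{main} is complete.\qed

\appendix
\section{Some useful estimates}

We write $W^{2,1}_{p'}$ for the space of functions with $\varphi,\varphi_t,\varphi_\mu,\varphi_{\mu\mu}\in L^{p'}$. The interior estimates below hold on smaller boxes with the same final time.

\begin{lemm}\label{quoted}
(i) Let $3<p'<\infty$, and let $\varphi\in W^{2,1}_{p'}$ solve $\varphi_t-\fa\varphi_{\mu\mu}+\fb\varphi_\mu=g$ in a box. Assume that $\fb$ is bounded and that $\|\fa-1\|_\infty$ is small in terms of $p'$. Then the interior $W^{2,1}_{p'}$ norm of $\varphi$ is at most $C(\|\varphi\|_\infty+\|g\|_{p'})$. This norm controls the parabolic $C^{1-3/p'}$ norm of $\varphi_\mu$. On a parabolic box of size $\lambda$, it controls $\lambda^{3/p'-2}$ times the distance in $L^\infty$ from $\varphi$ to the affine functions of $\mu$.

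(ii) Let $\varphi$ be a weak solution of $(\p_t+\eta\p_x)\varphi=\p_\eta(\fa\varphi_\eta)+\fb\varphi_\eta+g$ in a bounded box of $\R^3$. Assume that $\fa\approx1$ and $|\fb|\ls1$ are measurable, and let $p'>9$. Then an interior H\"older norm of $\varphi$ is at most $C(\|\varphi\|_2+\|g\|_{p'})$.
\end{lemm}

Part (i) follows from the $L^{p'}$ estimate for the heat equation by perturbation, together with the parabolic embedding theorem \cite{LSU}. Part (ii) is \cite[Theorem 1.2]{Zhu} in dimension one; see also \cite{GIMV}.

\begin{lemm}\label{mult}
Let $g\in S^a$ on the line, with $-3<a<0$. Let $\mathsf m(k,\eta)=|k|^{i/3}\phi_{\operatorname{sgn}k}(|k|^{1/3}|\eta|)$, where $i\in\{0,1\}$ and $\phi_\pm$ are Schwartz functions on $[0,\infty)$. Then, on each side of $\eta=0$,
\[
|\p_x^j\p_\eta^l\,\mathsf m(D_x,\eta)g|\ls\ell^{\,a-i-3j-l}\|g\|_{a,j+l+2}.
\]
\end{lemm}
\begin{proof}
Put $n=j+l+2$ and normalize $\|g\|_{a,n}=1$. The Littlewood--Paley piece of $g$ at frequency $N$ is $O(N^{-a/3}(1+Nd_0^3)^{-n})$. For $Nd_0^3\le1$, this uses the local integrability of $|x|^{a/3}$. Otherwise, integrate by parts $n$ times within distance $d_0^3/2$ of the point, and use the decay of the kernel elsewhere.

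Applying $\p_x^j\p_\eta^l\mathsf m$ gives $O(N^{j+(i+l-a)/3}(1+N\ell^3)^{-n})$. The exponent of the first factor lies strictly between $0$ and $n$. Summing over dyadic $N$ gives the result.
\end{proof}

The last lemma is a velocity averaging estimate of the kind proved by Bouchut \cite{Bo}. We include a proof because it must hold up to the final time.

\begin{lemm}\label{aver}
If $(\p_t+\eta\p_x)\varphi=g$ on $(-\infty,0)\times\R^2$, then
\[
\|\varphi\|_{L^2_tH^{1/20}_{x,\eta}}\ls\|\varphi\|_{L^2}+\|g\|_{L^2_{t,x}H^{-1}_\eta}+\|\varphi_\eta\|_{L^2_{t,x}L^1_\eta}.
\]
\end{lemm}
\begin{proof}
Normalize the right side to $1$. Let $(k,\zeta)$ be dual to $(x,\eta)$, and let $L\ge2$. For fixed $\zeta$ we have $\|\hat\varphi\|_{L^2_{t,k}}\ls|\zeta|^{-1}$. So the region $|\zeta|>L$ contributes $O(L^{-1/2})$ in $L^2$.

For $|\zeta|\le L$ and $|k|\ge L^5$, put $\tau=L^2/|k|$. The equation gives
\[
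\hat\varphi(t,k,\zeta)=\frac1\tau\int_0^\tau\hat\varphi(t-\sigma,k,\zeta+k\sigma)\,d\sigma+\int_0^\tau\Big(1-\frac\sigma\tau\Big)\hat g(t-\sigma,k,\zeta+k\sigma)\,d\sigma .
\]
On this region, the first term has $L^2$ norm $O(L^{-1/2})$, by Jensen's inequality and Fubini's theorem. The second has norm $O(L^{-1})$. Hence the part of $\varphi$ at frequencies above $2L^5$ has $L^2$ norm $O(L^{-1/2})$. A dyadic sum completes the proof.
\end{proof}

\end{document}
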